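# Hecke stable covers and Igusa curves

Claude

*Autonomous unpublished manuscript*

## Introduction

The purpose of this paper is to find all the covers of a modular curve in characteristic $p$ to which a Hecke correspondence lifts. Fix a prime $p\ge5$ and put $k=\overline{\mathbb F}_p$. Let $F$ be the union of the function fields of the modular curves $X(N)/k$ with $p\nmid N$, viewed as a field of $q$-expansions. Let $I_n/F$ be the extension defined by the Igusa curves of level $p^n$, let $I_\infty=\bigcup I_n$, and let $\eta=q^{1/24}\prod(1-q^i)$, read modulo $p$.

Let $X$ be a curve lying between $X(N)$ and the $j$-line. If $m\geq1$ and $N'$ is a multiple of $Nm$ prime to $p$, there are maps $\pi_1,\pi_2:X(N')\to X$ with $\pi_1^*f=f(q)$ and $\pi_2^*f=f(q^m)$. Say that *the $m$th Hecke correspondence lifts* to a cover $C\to X$ if, for some $N'$, the normalised pull-backs $\pi_1^*C$ and $\pi_2^*C$ are isomorphic over $X(N')$.

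THEOREM 1. *Let $C\to X$ be a finite separable map of smooth connected curves. The following are equivalent.*

1. *For one integer $m>1$ prime to $p$, the $m$th Hecke correspondence lifts to $C$.*
2. *For every $m$ prime to $p$, the $m$th Hecke correspondence lifts to $C$.*
3. *For some $n$, the field $k(C)$ embeds over $k(X)$ in $I_n(\eta)$.*

Nothing is assumed about the ramification or the Galois group of $C$. The Igusa curves do not give the whole answer, because $\eta\notin I_\infty$. In fact
$$\mathrm{Gal}(I_\infty(\eta)/F)\cong \mathbb Z/2(p-1)\mathbb Z\times\mathbb Z_p .$$

There are several reasons to want such a classification. The first is that it solves a form of the congruence subgroup problem in characteristic $p$. Over $\mathbb C$, statements that a Hecke stable cover is a congruence cover rest on the theorem of Mennicke [Me] and Serre [S1] for $\mathrm{SL}_2(\mathbb Z[1/\ell])$; see [T], [B] and [CDT, §4]. In characteristic $p$ the closest result is Ihara's theorem [I] on covers in which the supersingular points split. All of these concern covers which are étale away from the cusps and come from characteristic zero. A cover in characteristic $p$ may be wildly ramified at the supersingular points, and then there is no arithmetic group to which those results apply.

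The second reason comes from work of Krishnamoorthy [Kr, §3]. He asks whether an étale correspondence without a core in characteristic $p$ must be related to a Hecke correspondence, and whether it must be one of infinitely many such correspondences between the same curves. He gives Igusa curves as a basic example peculiar to characteristic $p$. We answer both questions affirmatively for all lifts of the Hecke correspondences $T_\ell$ of modular curves (Corollary 3). Similarly, Theorem 1 identifies every recursive tower obtained by lifting the recursion of one of Elkies' elliptic modular towers [E]. We say nothing about correspondences which do not lie over a modular one, nor about $p=2,3$.

The third reason is that the theorem gives a criterion for an algebraic $q$-series modulo $p$ to be modular, and a superrigidity theorem for Hecke stable local systems. These are Corollaries 1 and 2.

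The proof runs as follows. A cover as in Theorem 1 gives a Galois extension $E/F$ preserved by $\mathrm{SL}_2(\mathbb Q_\ell)$. We show that the Hecke action is transitive on the supersingular points of $E$. Hence there is only one inertia group, and a Frobenius which fixes one supersingular point fixes them all. With Ihara's theorem this shows that $E/F$ is totally ramified. We bound the tame part using central extensions of $\mathrm{SL}_2$ and the mass formula. We bound the wild part by a local calculation with the operators $U$ and $\theta$.

The transitivity is a version of the "one clump" theorems of Hallouin and Perret [HP] and Krishnamoorthy [Kr]. The tame calculation is modelled on Moore's uniqueness of reciprocity laws [Mo], and is an analogue of Deligne's theorem [D]. The wild calculation adapts Serre's estimate for $U$ [S2] and the $\theta$-cycles of Tate and Jochnowitz [J].

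## 1. Stable extensions

All levels $N$ will be prime to $p$ and at least $3$. We fix compatible roots of unity in $k$, so that $X(N)$ is connected. For modular and Igusa curves we refer to [KM]. The $q$-expansion embeds $F$ in
$$\mathcal T=\bigcup_N k((q^{1/N})),$$
the maximal tamely ramified extension of $k((q))$.

Let $\mathbb A^p$ be the ring of finite adeles away from $p$, let $\mathbf G=\mathrm{SL}_2(\mathbb A^p)$, and let $K(N)\subset K(1)=\mathrm{SL}_2(\widehat{\mathbb Z}^p)$ be the principal congruence subgroups. The group $\mathbf G$ acts on $F$ through prime-to-$p$ quasi-isogenies. We recall the following facts.

- $\mathrm{Gal}(F/k(X(N)))=K(N)$ and $\mathrm{Gal}(F/k(j))=K(1)/\{\pm1\}$.
- For positive $b\in\mathbb Z_{(p)}^\times$, the automorphism $\sigma_b:q^x\mapsto q^{bx}$ of $\mathcal T$ maps $F$ onto itself. It normalises $\mathbf G$, acting as conjugation by $\mathrm{diag}(1,b)$. The element $\delta_b=\mathrm{diag}(b^{-1},b)$ of $\mathbf G$ acts as $\sigma_{b^2}$.
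- The upper unipotent matrix with entry $b\in\mathbb A^p$ acts by $q^x\mapsto e(bx)q^x$, where $e:\mathbb A^p\to k^\times$ is a character with kernel $\widehat{\mathbb Z}^p$.

By a point of an algebraic extension of $k(j)$ we mean a nontrivial place over $k$. It is ordinary, supersingular or a cusp according to the value of $j$.

An automorphism $g$ of $F$ carries a Galois extension $E/F$ to another one, $gE$. We say that $g$ *preserves* $E$ if $gE=E$, that is, if $g$ extends to an automorphism of $E$. Suppose that $E/F$ has finite Galois group $G$. For sufficiently divisible $N$ we have $E=FL$ with $L/k(X(N))$ Galois of group $G$. Then $K(N)$ acts on $E$, fixing $L$ and commuting with $G$. We always assume that such an $N$ and $L$ have been chosen.

Fix a prime $\ell\ne p$ and put $S=\mathrm{SL}_2(\mathbb Q_\ell)\subset\mathbf G$. Call an extension of $F$ *stable* if it is finite, Galois and preserved by $S$. A compositum of stable extensions is stable. So is the translate of a stable extension by any automorphism of $F$ normalising $S$.

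Given $N$, there is a power $b>1$ of $\ell$ with $\delta_b\in S\,K(N)$. So an element of $F$ fixed by $S$ satisfies $f(q^{b^2})=f(q)$ for some $b>1$. Hence
$$F^S=k. \tag{1}$$

Here are the examples. The group $\mathbf G$ acts on $I_n$ by transporting the Igusa structure along quasi-isogenies. So $I_n$ is stable, and by Igusa's theorem its Galois group is $(\mathbb Z/p^n\mathbb Z)^\times$.

Next let $A$ be the Hasse invariant. It has $q$-expansion $1$, and its zeros are the supersingular points, each simple. The form $\eta^2$ has weight one and level $12$ and vanishes only at the cusps. Therefore
$$u=A/\eta^{2(p-1)}\in F$$
is a uniformiser at every supersingular point. Thus $F(\eta)=F(u^{1/(2p-2)})$ is cyclic of degree $2(p-1)$ and totally ramified at those points. The group $K(1)$ multiplies $u$ by constants. For a positive integer $b$ prime to $p$, the ratio $u/\delta_bu$ is the $2(p-1)$th power of $\eta(q^{b^2})/\eta(q)$. This eta quotient is a modular unit whose level involves only primes dividing $6b$, so it lies in $F$. As $K(1)$ and the $\delta_b$ generate $\mathbf G$, the field $F(\eta)$ is preserved by $\mathbf G$, and is stable.

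The Igusa curve of level $p$ is obtained by adjoining a weight one form $a$ with $a^{p-1}=A$ and $q$-expansion $1$. Put $t=a/\eta^2$. Then
$$t^{p-1}=u,\qquad I_1=F(t),\qquad F(\eta)=F(t^{1/2}).$$

LEMMA 1. *Let $E$ be stable, with Galois group $G$. Every Galois subextension of $E/F$ is stable. Moreover there is a perfect group $H$ of $k$-automorphisms of $E$ with the following properties.*

1. *$H$ commutes with $G$ and induces on $F$ the same group of automorphisms as $S$.*
2. *$H$ contains an open subgroup of $K(N)\cap S$.*
3. *If an automorphism of $E$ maps $F$ onto itself and commutes there with $S$, then it commutes with $H$.*

The group $S$ is generated by divisible subgroups, so the homomorphism $S\to\mathrm{Out}(G)$ is trivial. This gives the first assertion. It also shows that the extensions to $E$ of elements of $S$ which commute with $G$ form a central extension $\widetilde S$ of $S/\{\pm1\}$ by the centre $Z(G)$.

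Let $H$ be the commutator subgroup of $\widetilde S$. Then $\widetilde S=H\,Z(G)$, so $H$ is perfect and has the first property. The intersection of $H$ with $K(N)\cap S$ has finite index in this compact $\ell$-adic Lie group, so it is open. Finally, if $\tau$ is as in the third property, then $s\mapsto\tau s\tau^{-1}s^{-1}$ is a homomorphism $\widetilde S\to Z(G)$, and so it kills $H$. This proves the lemma.

LEMMA 2. *A stable extension $E/F$ is unramified at the ordinary points and at the cusps. It embeds over $F$ in $\mathcal T$.*

The set of points of $F$ which ramify in $E$ is preserved by $S$ and has finite image in $X(N)$. An ordinary elliptic curve has cyclic isogenies of degree $\ell^{2i}$ to curves whose endomorphism rings have arbitrarily large conductor. So $j$ takes infinitely many values on the $S$-orbit of an ordinary point, and no such point ramifies.

The group $K(1)$ normalises $S$ and is transitive on the cusps of $F$. It therefore remains to show that $E\mathcal T=\mathcal T$ for every stable $E$. The Galois group of $E\mathcal T/\mathcal T$ is a $p$-group. If it is nontrivial, its characters with values in $\mathbb F_p$ form a nonzero finite subgroup of $\mathcal T/\wp\mathcal T$, where $\wp f=f^p-f$. This subgroup is preserved by $\sigma_{b^2}$, where $b>1$ is a power of $\ell$ with $\delta_b\in S\,K(N)$. But each class in $\mathcal T/\wp\mathcal T$ is represented uniquely by a finite sum $\sum c_xq^{-x}$ over positive $x\in\mathbb Z_{(p)}^\times$. So no nonzero class has a finite orbit under $\sigma_{b^2}$, and the lemma follows.

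Write $K(N)=(K(N)\cap S)\times K(N)^\ell$. By Lemma 1, $K(N)^\ell$ commutes with $H$.

LEMMA 3. *Let $E$ be stable and let $V$ be an open subgroup of $K(N)^\ell$. Then $HV$ acts transitively on the supersingular points of $E$.*

Suppose that these points are divided into two nonempty $HV$-stable sets $\Sigma_1$ and $\Sigma_2$. The group $HV$ contains an open subgroup $W$ of $K(N)$. Let $C$ be the complete smooth curve with function field $E^W$. Then $\Sigma_i$ is the preimage of a reduced divisor $D_i$ on $C$, say of degree $d_i$. Since $k=\overline{\mathbb F}_p$, the class of $d_2D_1-d_1D_2$ is torsion. Choose $f\in k(C)$ whose divisor is a positive multiple of $d_2D_1-d_1D_2$.

The extension $E/k(C)$ is unramified at the supersingular points. So $f$ has constant order on each $\Sigma_i$, and it is a unit at every other point of $E$. For $h\in H$ the function $hf/f$ is therefore a unit everywhere, and hence constant. As $H$ is perfect, it fixes $f$. The coefficients of $\prod_{g\in G}(T-gf)$ are then fixed by $S$, so they lie in $k$ by (1). Thus $f$ is constant, which is absurd.

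We can now prove the main global result.

THEOREM 2. *A stable extension of $F$ is totally ramified at every supersingular point.*

Let $E$ be stable. The inertia group of a point of $E$ is its stabiliser in $G$. Since $HV$ commutes with $G$, Lemma 3 shows that all supersingular points have the same inertia group. This group is normal. By Lemmas 1 and 2 its fixed field is stable and everywhere unramified over $F$. So we may suppose that $E/F$ is everywhere unramified, and we must show that $E=F$.

Let $\varphi$ be the semilinear automorphism of $F$ obtained by conjugating by the $p^2$-power automorphism of $k$ and dividing the level structure by $-p$. It commutes with $\mathbf G$. It fixes every supersingular point of $F$, because a supersingular elliptic curve has a model over $\mathbb F_{p^2}$ with Frobenius $-p$. Its fixed field $F^\varphi$ defines models of the curves $X(N)$ over $\mathbb F_{p^2}$. Ihara [I] proved that a connected finite étale cover of this model of $X(N)$, in which every supersingular point splits completely, is dominated by the model of some $X(N')$.

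The field $E$ has only finitely many translates under powers of $\varphi$. Replacing $E$ by their compositum, we may suppose that $\varphi$ preserves $E$. Choose a supersingular point $x_0$ of $E$ and an extension $\widetilde\varphi$ of $\varphi$ which fixes $x_0$. By Lemma 1, $\widetilde\varphi$ commutes with $H$, so it fixes every point of $Hx_0$.

We claim that $\widetilde\varphi$ fixes every supersingular point $x$ of $E$. Given $f\in E^\times$, choose $V$ fixing both $f$ and $\widetilde\varphi f$. By Lemma 3 we can write $x=vhx_0$ with $v\in V$ and $h\in H$. Then
$$\mathrm{ord}_x(f)=\mathrm{ord}_{hx_0}(f)=\mathrm{ord}_{hx_0}(\widetilde\varphi f)=\mathrm{ord}_x(\widetilde\varphi f),$$
which proves the claim.

The closed subgroup of $\mathrm{Gal}(E/F^\varphi)$ generated by $\widetilde\varphi$ maps isomorphically onto $\mathrm{Gal}(k/\mathbb F_{p^2})$. Its fixed field $E_0$ is thus finite over $F^\varphi$, and $E=kE_0$. By the claim, every supersingular place of $E_0$ has residue field $\mathbb F_{p^2}$.

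Write $E_0=F^\varphi L_0$, with $L_0$ finite over the function field of the model of $X(N)$. The cover defined by $L_0$ is étale away from the cusps, tame at the cusps, and completely split at the supersingular points. After enlarging $N$ it is étale everywhere, by Abhyankar's lemma. Ihara's theorem gives $L_0\subset F^\varphi$, and so $E=F$.

## 2. Tame and wild inertia

By Theorem 2, the Galois group of a stable extension has a normal Sylow $p$-subgroup with cyclic quotient. We treat the quotient first.

We need the following results of Moore [Mo]. Let $r$ be a prime and $G$ a finite abelian group. Topological central extensions of $\mathrm{SL}_2(\mathbb Q_r)$ by $G$ are classified, functorially in $G$, by homomorphisms $\chi_r:\mu(\mathbb Q_r)\to G$. In the extension attached to $\chi_r$, lifts of $\mathrm{diag}(b^{-1},b)$ and $\mathrm{diag}(c^{-1},c)$ have commutator $\chi_r((b,c)_r)^2$, where $(\ ,\ )_r$ is the norm residue symbol.

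THEOREM 3. *A stable extension of degree prime to $p$ is contained in $F(\eta)$.*

We may suppose that the extension $E$ contains $F(\eta)$. By Theorem 2 its Galois group $G$ is cyclic, say of order $2n$, and we must show that $n\mid p-1$. By Lemma 2 we may regard $E$ as a subfield of $\mathcal T$. Enlarging $N$, we may suppose that $L\subset k((q^{1/N}))$.

For $g\in\mathbf G$, the compositum of $E$ and $gE$ is stable of degree prime to $p$, and so is cyclic. Hence $gE=E$. The resulting homomorphism $\mathbf G\to\mathrm{Aut}(G)$ is trivial on $K(N)$ and on each $\mathrm{SL}_2(\mathbb Q_r)$, so it is trivial. The pairs consisting of an element of $\mathbf G$ and an extension of it to $E$ therefore form a topological central extension of $\mathbf G$ by $G$, split over $K(N)$. Let $\chi_r$ describe its restriction to $\mathrm{SL}_2(\mathbb Q_r)$.

We first show that $\chi_r^2=1$ for all $r\ne p$. This is clear for $r=2$. Let $r$ and $b$ be distinct odd primes different from $p$. The elements $\delta_r$ and $\delta_b$ have the commuting lifts $\sigma_{r^2}$ and $\sigma_{b^2}$.

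We can also compute their commutator one prime at a time. Indeed each local factor of $\mathbf G$ is perfect, so its preimage commutes with the preimage of its centraliser. The components at primes not dividing $Nrb$ contribute nothing, because they lie in $K(N)$. The norm residue symbol of two units is trivial at an odd prime. Thus
$$\chi_r((r,b)_r)^2\,\chi_b((r,b)_b)^2=1.$$
By Dirichlet's theorem we may take $b$ to be a primitive root modulo $r$, so that $(r,b)_r$ generates $\mu(\mathbb Q_r)$. If $r\nmid n$ we may also take $b\equiv-1\bmod 2n$. Then $(b-1,2n)=2$, so $\chi_b^2=1$ and hence $\chi_r^2=1$. If $r\mid n$, take $b\nmid n$ and apply the case just proved to $\chi_b$.

Let $E_1/F$ be the subextension of degree $n$. We have shown that the central extension attached to $E_1$ splits over every $\mathrm{SL}_2(\mathbb Q_r)$. Use these splittings at the primes dividing $N$, and the given action of $K(N)$ at the other primes. We obtain a continuous action of $K(1)$ on $E_1$ which commutes with $\mathrm{Gal}(E_1/F)$.

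In this action the upper unipotent matrices act as they do on $\mathcal T$. At a prime $r\mid N$ this holds because two splittings over the divisible group $\mathbb Q_r$ must agree. Away from $N$ it holds because $L\subset k((q^{1/N}))$.

Write $E_1=F(y)$ with $y^n\in F$. The line $Fy$ is preserved by $K(1)$, and $-1$ acts on it by $(-1)^\epsilon$, with $\epsilon\in\{0,1\}$. Let $M$ be the $F$-line of meromorphic modular forms of weight one and arbitrary level. The element $-1$ acts on $M$ by $-1$. By Hilbert's Theorem 90, the line $Fy\otimes_F M^{\otimes\epsilon}$ contains a nonzero element $z$ fixed by $K(1)$. So $z^n$ is a meromorphic modular form of level one and weight $\epsilon n$.

We compute the orders of $z^n$ modulo $n$, measuring them away from the cusp on a fine modular curve.

- The $q$-expansion of $z$ is fixed by the upper unipotent matrices in $K(1)$, so it lies in $k((q))$. Hence $n$ divides $\mathrm{ord}_q(z^n)$.
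- At an ordinary point the order is divisible by $n$, by Lemma 2.
- At a supersingular point the order is congruent to that of $y^n$, and so is prime to $n$ by Theorem 2. Its class $c$ modulo $n$ does not depend on the point. Indeed $\mathbf G$ fixes the class of $y^n$ in $F^\times/F^{\times n}$, and it is transitive on the supersingular points of $F$ by Lemma 3.

The valence formula and the Eichler–Deuring mass formula read
$$12\,\mathrm{ord}_q(z^n)+\sum_{\mathcal E}\frac{24}{\#\mathrm{Aut}\,\mathcal E}\,\mathrm{ord}_{\mathcal E}(z^n)=\epsilon n,\qquad \sum_{\mathcal E\ \mathrm{supersingular}}\frac{24}{\#\mathrm{Aut}\,\mathcal E}=p-1 .$$
Here $\mathcal E$ runs over isomorphism classes of elliptic curves over $k$, and the coefficients are integers. Reducing modulo $n$ gives $c(p-1)\equiv0$. So $n\mid p-1$, as required.

The wild part is controlled by a purely local statement.

LEMMA 4. *Let $R=k((t^{1/2}))$ and let $\xi=t^{p+1}v\,dt/t$, with $v\in k[[t^{p-1}]]^\times$, be a differential fixed by the Cartier operator. Let $\Lambda$ be a group of continuous $k$-automorphisms of $R$ which fix $\xi$ and commute with $\mathrm{Gal}(R/k((t^{p-1})))$. Suppose that $\Lambda$ contains elements $\gamma_0$ and $\gamma_1$ such that*

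1. *$\gamma_0t=\zeta t+\cdots$, where $\zeta$ has order $p+1$;*
2. *$\gamma_1t^{1/2}=t^{1/2}(1+ct^{p-1}+\cdots)$, where $c\ne0$.*

*Then $\Lambda$ fixes at most $p$ elements of $R/\wp R$.*

For $f\in R$ let $w(f)\in\frac12\mathbb Z\cup\{-\infty\}$ be the order of its pole, so that $w(t^{-1})=1$. We say that $m\in\frac12\mathbb Z$ is prime to $p$ if $2m$ is. Every nonzero class in $R/\wp R$ has a representative $f$ with $w(f)$ positive and prime to $p$. We call such an $f$ *reduced*. No reduced element lies in $\wp R$. Comparing leading terms gives, for $f\ne0$,
$$w(\gamma_0f-f)=w(f)\quad\text{unless } w(f)\in(p+1)\mathbb Z, \tag{2}$$
$$w(\gamma_1f-f)\le w(f)-(p-1),\quad\text{with equality if } w(f)\text{ is prime to }p. \tag{3}$$

Let $\mathcal C$ be the Cartier operator, and put $\theta f=df/\xi$ and $Uf=\mathcal C(f\xi)/\xi$. These operators commute with $\Lambda$. As $\mathcal C\xi=\xi$, we have $U(f^p)=f$. For the same reason $\xi$ is a logarithmic differential, so $\theta^p=\theta$. From the shape of $\xi$ we get
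$$w(\theta f)\le w(f)+p+1,\quad\text{with equality if } w(f)\text{ is prime to }p, \tag{4}$$
$$w(Uf)-(p+1)\le \bigl(w(f)-(p+1)\bigr)/p. \tag{5}$$

For an integer $i\ge1$ let $\mathcal V_i$ be the $k$-vector space of all $\psi\in R$ such that $w(\gamma\psi-\psi)\le i(p+1)$ for every $\gamma\in\Lambda$. By (4), $\theta\mathcal V_i\subset\mathcal V_{i+1}$. We have
$$\psi\in\mathcal V_i\ \text{ and }\ w(\psi)>i(p+1)\quad\Longrightarrow\quad w(\psi)\in p(p+1)\mathbb Z. \tag{6}$$
Indeed (2) shows that $w(\psi)\in(p+1)\mathbb Z$. Then $w(\psi)-(p-1)>i(p+1)$, and (3) shows that $p$ divides $w(\psi)$.

Let $f$ be a reduced representative of a nonzero class fixed by $\Lambda$, and put $m=w(f)$. We will show that $m=p^2-1$. By (2), $m\in(p+1)\mathbb Z$. If $m=p+1$ then $w(\gamma_1f-f)=2$ by (3), which is impossible in $\wp R$. So $m>p+1$.

By (5), $w(U^if)<m$ for all $i\ge1$, and there is an $n$ with $w(U^{n+1}f)\le p+1$. Put
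$$h=f-\wp\bigl(Uf+U^2f+\cdots+U^nf\bigr).$$
Then $Uh=U^{n+1}f$, and $w(\theta h)=m+p+1$ by (4). For $\gamma\in\Lambda$ write $\gamma h-h=g^p-g$. Applying $U$ gives $w(g-Ug)\le p+1$, and so $w(g)\le p+1$ by (5). Applying $\theta$ gives $\gamma\theta h-\theta h=-\theta g$. Hence $\theta h\in\mathcal V_2$, and (6) shows that $m+p+1\in p(p+1)\mathbb Z$.

Decompose $R$ according to the class of the exponent of $t$ modulo $(p-1)\mathbb Z$. This is the decomposition into eigenspaces for $\mathrm{Gal}(R/k((t^{p-1})))$, so $\Lambda$ preserves each summand. The operator $\theta$ shifts the class by $-2$. Let $\psi$ be the component of $\theta h$ containing its leading term. Then $\psi$ lies in $\mathcal V_2$ and in the image of $\theta$, so $\theta^{p-1}\psi=\psi$. Put $w_i=w(\theta^i\psi)$. Thus
$$w_0=w_{p-1}=m+p+1,\qquad w_{i+1}\equiv w_i+2\pmod{p-1},$$
and $\theta^i\psi\in\mathcal V_p$ for $0\le i\le p-2$.

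Suppose that $w_{p-1}\ge2p(p+1)$. If $i\le p-2$ and $w_{i+1}$ is a multiple of $p(p+1)$ which is at least $2p(p+1)$, then
$$w_i\ge w_{i+1}-(p+1)>p(p+1).$$
By (6), $w_i$ is also a multiple of $p(p+1)$, and therefore $w_i\ge w_{i+1}$. By descending induction $w_0\ge w_1\ge\cdots\ge w_{p-1}=w_0$. This contradicts the congruence above, because $p\ge5$. So $m+p+1=p(p+1)$, that is, $m=p^2-1$.

Finally let $f_1$ and $f_2$ be reduced representatives of two nonzero fixed classes. Let their leading coefficients be $\lambda_1$ and $\lambda_2$, and put $\lambda=\lambda_1/\lambda_2$. If $\gamma f_i-f_i=\wp g$ then $w(g)<p$, so $\theta f_i\in\mathcal V_2$. The element $\psi'=\theta(f_1-\lambda f_2)$ thus lies in $\mathcal V_2$ and has $w(\psi')<p(p+1)$. By (6), $w(\psi')\le2p+2$, and so by (3)
$$w(\gamma_1\psi'-\psi')\le p+3 .$$

On the other hand $\gamma_1f_i-f_i$ has leading term $2c\lambda_it^{-p(p-1)}$. It therefore equals $\wp g_i$, where $g_i$ has leading term $(2c\lambda_i)^{1/p}t^{-(p-1)}$. If $\lambda\notin\mathbb F_p$ then $w(g_1-\lambda g_2)=p-1$, and
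$$w(\gamma_1\psi'-\psi')=w\bigl(\theta(g_1-\lambda g_2)\bigr)=2p>p+3 .$$
Hence $\lambda\in\mathbb F_p$. Then $f_1-\lambda f_2$ represents a fixed class and has a pole of order less than $p^2-1$, so its class is zero. The lemma is proved.

THEOREM 4. *Let $E$ be a stable extension containing $F(\eta)$, and suppose that $P=\mathrm{Gal}(E/F(\eta))$ is a $p$-group. Then $P$ is cyclic.*

Choose $N$ divisible by $12$ and such that $t\in L$. Then our action of $K(N)$ on $E$ restricts to the natural action on $I_1$. The restriction of $H$ to $I_1$ is a perfect subgroup of $S\cdot\mathrm{Gal}(I_1/F)$ which maps onto $S/\{\pm1\}$, so it is $S$. Put $V=K(N)^\ell$. We conclude that $HV$ induces on $I_1$ exactly the natural action of $SV$.

Let $x$ be a supersingular point of $F$. By Theorem 2 there is a single point of $E$ above $x$. Let $\Lambda$ be its stabiliser in $HV$. The completion of $F(\eta)$ at this point is $R=k((t^{1/2}))$, and the completion of $E$ has Galois group $P$ over $R$. Since $\Lambda$ commutes with $\mathrm{Gal}(E/F)$, it fixes every element of the subgroup $\mathrm{Hom}(P,\mathbb F_p)$ of $R/\wp R$. It therefore suffices to check the hypotheses of Lemma 4.

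Let $\xi$ be the image of $a^2$ under the Kodaira–Spencer map. Its $q$-expansion is $dq/q$, so it is fixed by the Cartier operator. It is fixed by $\mathbf G$, because the Kodaira–Spencer map is compatible with quasi-isogenies of degree one. The image of $\eta^4$ is a differential on $X(N)$ with no zero or pole at $x$. So $\xi$ is $t^2\,du$ times a unit of $k[[u]]$, which is the required shape.

Let $\mathcal E$ be the elliptic curve at $x$, and let $D^1$ be the norm one group of $D=\mathrm{End}(\mathcal E)\otimes\mathbb Q$. The level structure identifies $D^1(\mathbb A^p)$ with $\mathbf G$, and $D^1(\mathbb Q)$ fixes $x$. By strong approximation, $D^1(\mathbb Q)\cap SV$ is dense in $D^1(\mathbb Q_p)$. Each element $\gamma$ of this intersection is induced on $I_1$ by an element of $\Lambda$.

The value of $\gamma t/t$ at $x$ is, up to inversion, the scalar by which $\gamma$ acts on the cotangent space of $\mathcal E$. This character maps $D^1(\mathbb Q_p)$ onto $\mu_{p+1}$, which gives $\gamma_0$.

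Let $\mathcal O$ be the maximal order of $D\otimes\mathbb Q_p$, with uniformiser $\Pi$ of trace zero. Take $\gamma$ close to $(1+\Pi)/(1-\Pi)$. Then $\gamma\equiv1\bmod\Pi$ and $\gamma\notin\mathbb Z_p+\Pi^2\mathcal O$. By the Serre–Tate theorem, $k[[u]]$ is the equicharacteristic deformation ring of the formal group of $\mathcal E$, and $\gamma u-u$ cuts out the locus to which $\gamma$ lifts. Keating [Ke] proved that an endomorphism in $\mathbb Z_p+\Pi\mathcal O$ but not in $\mathbb Z_p+\Pi^2\mathcal O$ lifts modulo $u^2$ and not modulo $u^3$. So $\gamma u-u$ vanishes to order exactly two. As $u=t^{p-1}$ and $\gamma t/t$ has value $1$ at $x$, it follows that $\gamma t/t-1$ has order exactly $p-1$ in $t$. For $\gamma_1$ we take the square of a lift of $\gamma$ to $\Lambda$.

## 3. Hecke stable covers

We first combine the results above to list the stable extensions.

THEOREM 5. *Let $\ell\ne p$ be a prime. A finite Galois extension of $F$ is preserved by $\mathrm{SL}_2(\mathbb Q_\ell)$ if and only if it is contained in $I_\infty(\eta)$.*

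We have seen that $I_n(\eta)$ is stable, and so are its subextensions. Conversely let $E$ be stable. Choose $n$ with $p^{n-1}\ge[E:F]$, and let $E'$ be the compositum of $E$ and $I_n(\eta)$. By Theorem 2, $\mathrm{Gal}(E'/F)$ has a normal Sylow $p$-subgroup $P$. Its fixed field is $F(\eta)$ by Theorem 3, and $P$ is cyclic by Theorem 4. Now $P$ embeds in
$$\mathrm{Gal}(E/F)\times\mathrm{Gal}(I_n(\eta)/F(\eta)),$$
so its exponent is at most $p^{n-1}$. It maps onto the second factor, which has order $p^{n-1}$. Hence $E'=I_n(\eta)$.

Since $\mathrm{Gal}(I_\infty(\eta)/F)$ is procyclic, there is at most one stable extension of each degree. A stable extension is therefore preserved by $\mathbf G$ and by every $\sigma_m$.

Conversely, suppose that a Galois extension of $F$ is preserved by some $K(N)$ and by $\sigma_m$ for one integer $m>1$. Take $\ell\mid m$. The conjugates of $K(N)\cap S$ by powers of $\sigma_m$ contain all the upper and lower unipotent matrices of $S$. So the extension is preserved by $S$.

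We can now prove Theorem 1. Put $B=k(C)\otimes_{k(X)}F$. The $m$th Hecke correspondence lifts to $C$ exactly when the étale $F$-algebra $B$ is isomorphic to its translate by $\sigma_m$. If this holds for one $m>1$, then $\sigma_m$ preserves the splitting field of $B$. That field is then stable, and Theorem 5 gives the third condition. Suppose conversely that the third condition holds. As $I_n(\eta)$ is Galois over $k(X)$, the algebra $B$ is a product of subextensions of $I_n(\eta)/F$. Each of these is preserved by every $\sigma_m$. This gives the second condition, which implies the first.

COROLLARY 1. *Let $f\in k((q))$ be algebraic over $k(j)$, and let $m>1$ be prime to $p$. Then $f(q^m)\in F(f)$ if and only if $f\in I_\infty(\eta)$.*

The extension $F(f)/F$ is separable, since it lies in $\mathcal T$. If $f(q^m)\in F(f)$, comparing degrees shows that $\sigma_m$ maps $F(f)$ onto itself. So $\sigma_m$ preserves the Galois closure, which is therefore stable and lies in $I_\infty(\eta)$. The converse holds because $\sigma_m$ preserves every stable extension.

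COROLLARY 2. *Let $r$ be any prime and let $\rho$ be a continuous finite dimensional representation over $\overline{\mathbb Q}_r$ of the absolute Galois group of $k(X)$. Suppose that $\pi_1^*\rho\cong\pi_2^*\rho$ for some $m>1$ and some $N'$. Then $\rho$ factors through $\mathrm{Gal}(I_\infty(\eta)/k(X))$. If $r\ne p$, then on an open subgroup $\rho$ is a sum of symmetric powers of the $r$-adic Tate module of the universal elliptic curve. If $r=p$, then on an open subgroup it factors through the Igusa character.*

(By the Chebotarev density theorem, this applies to the geometric monodromy of a semisimple lisse sheaf defined over a finite field, if its Frobenius traces at $\pi_1(z)$ and $\pi_2(z)$ agree for all points $z$ over finite extensions.)

Let $\Omega/F$ be the extension cut out by $\rho$. It is preserved by $K(N)$ and by $\sigma_m$, and hence by $S$. Its Galois group is a compact $r$-adic Lie group. This is topologically finitely generated, so its open characteristic subgroups have trivial intersection. Their fixed fields are stable, and so $\Omega\subset I_\infty(\eta)$.

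The group $\mathrm{Gal}(I_\infty(\eta)/k(X))$ has an open subgroup of the form $\mathbb Z_p\times K(N_1)$, with $6\mid N_1$, whose image under $\rho$ is pro-$r$. The local factors of $K(N_1)$ at primes other than $r$ have no nontrivial pro-$r$ quotient. This settles the case $r=p$. If $r\ne p$ we are left with a continuous representation of an open subgroup of $\mathrm{SL}_2(\mathbb Z_r)$. Near the identity it agrees with an algebraic representation of $\mathrm{SL}_2$, as one sees from the Lie algebra.

We end with Krishnamoorthy's questions. A correspondence $C_1\leftarrow Z\to C_2$ is called minimal if $k(Z)=k(C_1)k(C_2)$, and it has no core if $k(C_1)\cap k(C_2)=k$.

COROLLARY 3. *Let $Y=Y_1(N)/k$ with $N\ge4$, let $\ell\nmid Np$ be prime, and let $Y\leftarrow Y'\to Y$ be the Hecke correspondence $T_\ell$. Let $C_1\to Y$ and $C_2\to Y$ be finite separable covers by smooth connected curves. Suppose that the normalised pull-back of $C_1$ by the first projection is isomorphic over $Y'$ to that of $C_2$ by the second. Then $k(C_1)$ and $k(C_2)$ embed over $k(Y)$ in $I_\infty(\eta)$, and there are infinitely many minimal étale correspondences without a core between $C_1$ and $C_2$.*

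The two pull-backs have the same splitting field over $F$, and it is Galois over both copies of $k(Y)$. It is therefore preserved by the stabilisers in $S$ of two adjacent vertices of the tree. These generate $S$, so the first assertion follows from Theorem 5.

Using a component of the common pull-back, embed $k(C_1)$ and $k(C_2)$ in $I_\infty(\eta)$ over the two copies of $k(Y)$. Then $Fk(C_1)=Fk(C_2)$. Call this field $E$. It is preserved by $\mathbf G$, and it is unramified over each $k(C_i)$ away from the cusps.

For every large prime $r$, the action of $\mathrm{SL}_2(\mathbb Z_r)$ on $E$ fixes both $k(C_i)$. Let $g$ be an extension to $E$ of $\mathrm{diag}(r^{-1},r)\in\mathrm{SL}_2(\mathbb Q_r)$. The compositum of $k(C_1)$ and $gk(C_2)$ defines a minimal étale correspondence between $C_1$ and $C_2$. A function lying in both fields is fixed by a group of automorphisms of $E$ which induces all of $\mathrm{SL}_2(\mathbb Q_r)$ on $F$. Its minimal polynomial over $F$ has constant coefficients by (1), so the correspondence has no core. Finally, the translate by $g$ of the $j$-invariant on $C_2$ has $r(r+1)$ conjugates under $\mathrm{SL}_2(\mathbb Z_r)$. So the degrees of these correspondences tend to infinity with $r$.
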